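\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\hd}{\mathrm{dim}_\mathrm{H}}

\title[Measures of maximal dimension for surface diffeomorphisms]{On the existence and finiteness of ergodic measures of maximal dimension for surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let a $\mathrm{C}^\infty$ surface diffeomorphism contract area on a locally maximal set. We prove that this set carries at least one, and at most finitely many, ergodic measures of maximal Hausdorff dimension, provided the supremum of the dimensions is not approached by measures of vanishing entropy. The proviso is automatic if some ergodic measure has dimension greater than $1$. No hyperbolicity is assumed. Without the condition on area, existence fails even when all Lyapunov exponents are bounded away from zero.
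\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Every $\mathrm{C}^\infty$ diffeomorphism of a closed surface has an ergodic measure of maximal entropy, by Newhouse \cite{N}. When the topological entropy is positive there are only finitely many, by Buzzi, Crovisier and Sarig \cite{BCS1}. What remains of these theorems if entropy is replaced by Hausdorff dimension?

Given a compact invariant set $\Lambda$ of a surface diffeomorphism $f$, let
\[
 D=\sup\{\hd\mu\colon \mu \text{ is ergodic and } \mu(\Lambda)=1\}.
\]
An ergodic measure attaining this supremum is a \emph{measure of maximal dimension}. The dimension of a hyperbolic ergodic measure is a sum of two quotients, which is neither affine nor upper semicontinuous as a function of the measure. So the usual compactness argument does not apply.

The first answers concern uniformly hyperbolic sets. Barreira and Wolf \cite{BW} proved existence for basic sets, and Rams \cite{Ra} showed that uniqueness fails for some linear horseshoes. Wolf \cite{W} proved existence and finiteness for hyperbolic polynomial automorphisms of $\mathbb{C}^2$. For horseshoes with a parabolic fixed point, Urba\'nski and Wolf \cite{UW} gave a criterion for non-existence. This suggests introducing
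\[
 D_0=\lim_{\varepsilon\to0}\,\sup\{\hd\mu\colon \mu \text{ is ergodic},\ \mu(\Lambda)=1,\ h(\mu)<\varepsilon\}
\]
(with $\sup\emptyset=0$) and asking the question when $D>D_0$.

For general $\mathrm{C}^\infty$ diffeomorphisms, Buzzi, Crovisier and Sarig \cite{BCS2} proved that the dimension is upper semicontinuous on the ergodic measures whose entropy exceeds a positive constant. That set is not closed. As explained in the recent account \cite{Bu}, non-ergodic limits could be handled only for the stable and unstable dimensions taken separately. To our knowledge, existence for the dimension itself has remained open, and finiteness has not been established even for general basic sets. Our main result is the following.

\begin{theorem}\label{t1}
Let $f$ be a $\mathrm{C}^\infty$ diffeomorphism of a closed surface, and let $\Lambda$ be a locally maximal set on which $|\det Df|<1$. If $D>D_0$, and in particular if $D>1$, then the set of ergodic measures of maximal dimension on $\Lambda$ is non-empty and finite.
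\end{theorem}

The hypotheses with $D>1$ are robust. Fix a compact subset $N$ of the surface and write $\Lambda_f=\bigcap_{n\in\mathbb{Z}}f^n(N)$. Let $\mathcal{U}$ be the set of $\mathrm{C}^\infty$ diffeomorphisms $f$ such that $\Lambda_f\subset\operatorname{int}N$, $|\det Df|<1$ on $\Lambda_f$, and the number $D(f)$ associated with $\Lambda_f$ exceeds $1$.

\begin{theorem}\label{t2}
In the $\mathrm{C}^\infty$ topology:
\begin{enumerate}[(i)]
\item $\mathcal{U}$ is open;
\item $f\mapsto D(f)$ is continuous on $\mathcal{U}$;
\item if $f_k\to f$ in $\mathcal{U}$ and $\mu_k$ has maximal dimension for $f_k$, then every accumulation point of $(\mu_k)$ is a convex combination of the finitely many ergodic measures of maximal dimension of $f$.
\end{enumerate}
\end{theorem}

For instance, both theorems apply to an open set of H\'enon maps containing the Benedicks--Carleson parameters (Remark \ref{henon}). For arbitrary $\mathrm{C}^\infty$ diffeomorphisms, on the other hand, the answer to the existence question is negative, even when $D>D_0$.

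\begin{theorem}\label{t3}
There are $\mathrm{C}^\infty$ diffeomorphisms of the sphere with locally maximal sets $\Lambda$ carrying no ergodic measure of maximal dimension, of each of the following kinds:
\begin{enumerate}[(i)]
\item $D=\log4/\log3$, and every ergodic measure on $\Lambda$ has one Lyapunov exponent $\ge\frac12\log3$ and the other $\le-\frac12\log3$, so that $D_0=0$;
\item $|\det Df|<1$ on $\Lambda$.
\end{enumerate}
\end{theorem}

So neither hypothesis of Theorem \ref{t1} can be omitted. The second example is a parabolic horseshoe in the spirit of \cite{UW}, and is included for completeness. We also obtain finiteness for hyperbolic sets of $\mathrm{C}^{1+\alpha}$ diffeomorphisms, with no condition on area (Corollary \ref{cor}).

The method comes from Luzia's work \cite{L1,L2} on non-linear Lalley--Gatzouras carpets, where the dimension is also a sum of two quotients. He takes one summand as a parameter $t$ and builds a curve of potentials $\Phi_t$ whose pressure is non-positive and vanishes exactly at the maximizing measures. He then counts these measures by studying the pressure along the curve. In our setting the curve can be written down:
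\[
 \Phi_t=-D\left(t^2\phi^u+(1-t)^2\phi^s\right),
\]
where $\phi^u$ and $\phi^s$ are the logarithmic rates of expansion and contraction. (It lies in the two-parameter family used in \cite{BW}.) For each $t$ the maximization problem becomes affine, so non-ergodic limits do no harm. We combine this with the main inequality of \cite{BCS2} and with Sarig's coding \cite{Sa1}. The route from convergence of exponents to Pesin blocks, and from there to exponential tails, is the one found in \cite{BCS3} for measures of maximal entropy.

Section \ref{s2} contains the definitions and the results we quote. Section \ref{s3} studies the curve $\Phi_t$ and gives a criterion for existence and finiteness (Theorem \ref{crit}). In Section \ref{s4} we verify the criterion and prove Theorems \ref{t1} and \ref{t2}. Theorem \ref{t3} is proved in Section \ref{s5}.

\section{Ergodic measures on surfaces}\label{s2}

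\subsection{Definitions}
Throughout, $M$ is a closed Riemannian surface, $f$ is a $\mathrm{C}^{1+\alpha}$ diffeomorphism of $M$, and measures are Borel probabilities. A set $\Lambda$ is \emph{locally maximal} if $\Lambda=\bigcap_{n\in\mathbb{Z}}f^n(N)\subset\operatorname{int}N$ for some compact set $N$. For an invariant measure $\mu$, let $h(\mu)$ be its entropy and put
\[
 \lambda^u(\mu)=\lim_{n\to\infty}\frac1n\int\log\|Df^n\|\,d\mu,\qquad
 \lambda^s(\mu)=\lim_{n\to\infty}\frac1n\int\log\|Df^{-n}\|\,d\mu.
\]
These three numbers are the averages of their values on the ergodic components of $\mu$, and
\begin{equation}\label{jac}
 \lambda^s(\mu)=\lambda^u(\mu)-\int\log|\det Df|\,d\mu.
\end{equation}
An ergodic measure has Lyapunov exponents $\lambda^u$ and $-\lambda^s$. It is of \emph{saddle type} if $\lambda^u,\lambda^s>0$. By Ruelle's inequality, $h(\mu)>0$ implies $\min(\lambda^u,\lambda^s)\ge h(\mu)$. If $\lambda^u<0$, then the measure is carried by a hyperbolic attracting periodic orbit (see \cite{BP}).

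Given $\chi,\kappa,L>0$, the \emph{Pesin block} $K(\chi,\kappa,L)$ is the set of points $x$ for which there are lines $E^u,E^s\subset T_xM$ whose images $E^u_i,E^s_i$ under $Df^i$ satisfy
\[
 \|Df^{l}|E^s_i\|,\ \|Df^{-l}|E^u_i\|\le L\,e^{-2\chi l+\kappa|i|}\qquad(i\in\mathbb{Z},\ l\ge0).
\]
An ergodic measure giving positive mass to this block has $\lambda^u,\lambda^s\ge2\chi$.

\subsection{Hausdorff dimension}
The dimension $\hd\mu$ is the infimum of the Hausdorff dimensions of the sets of full measure. For an ergodic measure of saddle type, Young's formula \cite{Y} (see also \cite{BP}) states that
\begin{equation}\label{young}
 \hd\mu=\frac{h(\mu)}{\lambda^u(\mu)}+\frac{h(\mu)}{\lambda^s(\mu)}.
\end{equation}
If $f$ is $\mathrm{C}^2$, an ergodic measure of zero entropy has dimension at most the multiplicity of the exponent $0$ \cite[Theorem F]{LY}. Suppose that $\log|\det Df|\le-c<0$ on the support of an ergodic measure $\mu$. These facts, together with (\ref{jac}) and Ruelle's inequality, give
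\begin{equation}\label{low}
 \hd\mu\le1+h(\mu)/c.
\end{equation}
Hence $D_0\le1$ in the setting of Theorem \ref{t1}.

Infinite differentiability enters only through the next result.

\begin{theorem}[{\cite[Theorem B]{BCS2}}]\label{bcs}
Let $f_k\to f$ in $\mathrm{Diff}^\infty(M)$, and let $\nu_k$ be $f_k$-ergodic measures converging weakly to $\mu$. Suppose that $h(\nu_k)$ and $\lambda^u(\nu_k)$ have positive limits. Then $\mu=(1-\beta)\mu_0+\beta\mu_1$ for some $\beta\in(0,1]$ and $f$-invariant measures $\mu_0,\mu_1$ such that
\[
 \lim h(\nu_k)\le\beta\,h(\mu_1),\qquad \lim\lambda^u(\nu_k)=\beta\,\lambda^u(\mu_1).
\]
\end{theorem}

\subsection{Symbolic dynamics}
A countable directed graph defines the shift $(\Sigma,\sigma)$ of its bi-infinite paths, with the metric $\exp(-\min\{|n|\colon\omega_n\ne\omega'_n\})$. For a set $F$ of vertices we write $[F]=\{\omega\colon\omega_0\in F\}$.

\begin{theorem}[Sarig \cite{Sa1}; see also \cite{BCS1,BCS3}]\label{sarig}
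For every $\chi>0$ there are a countable directed graph with finite degrees, a H\"older map $\pi\colon\Sigma\to M$ with $\pi\circ\sigma=f\circ\pi$, and a number $\kappa>0$, with the following properties.
\begin{enumerate}[(a)]
\item For every ergodic $m$ on $\Sigma$, $h(\pi_*m)=h(m)$.
\item Every ergodic $\mu$ with $\lambda^u,\lambda^s>\chi$ equals $\pi_*m$ for some ergodic $m$.
\item There are bounded H\"older functions $\phi^u,\phi^s$ on $\Sigma$ such that, for every ergodic $m$,
\[
 \int\phi^u\,dm=\lambda^u(\pi_*m)\ge\chi/2,\qquad \int\phi^s\,dm=\lambda^s(\pi_*m)\ge\chi/2.
\]
\item For every $L$ there is a finite set $F$ of vertices such that, for every ergodic $m$, we have $m[F]\ge\pi_*m(K(\chi,\kappa,L))$.
\end{enumerate}
\end{theorem}

\begin{rem}
In (c), $\phi^u=\log\|Df|E^u\|$ and $\phi^s=-\log\|Df|E^s\|$, where the splitting is H\"older on $\Sigma$. Item (d) expresses the discreteness of Sarig's construction. For small $\kappa$, the Pesin charts at points of a block have size bounded below, and only finitely many of his charts exceed a given size. Moreover, two recurrent codes of the same point use affiliated symbols, and each symbol is affiliated to finitely many others. This is made explicit in \cite{BCS3} as the bornology property of the coding.
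\end{rem}

Now consider a one-sided Markov shift on a countable alphabet. It is \emph{finitely primitive} if there is a finite set of words of a common length such that any two symbols can be joined through one of them. A function $\phi$, possibly unbounded, is called H\"older if its oscillation on cylinders of length $l\ge1$ is at most $C\theta^l$, with $\theta<1$. It is \emph{summable} if $\sum_e\exp\sup_{[e]}\phi<\infty$.

\begin{theorem}[{Mauldin--Urba\'nski \cite[Chapter 2]{MU}}]\label{mu}
On a finitely primitive shift, a summable H\"older function $\phi$ has finite pressure $P(\phi)$ and an ergodic invariant Gibbs state $m_\phi$, which satisfies $m_\phi[e]\le C\exp\sup_{[e]}\phi$. If $\phi\in L^1(m_\phi)$, then
\[
 h(m)+\int\phi\,dm\le P(\phi)
\]
for every invariant $m$ with $\phi\in L^1(m)$, with equality exactly when $m=m_\phi$. For H\"older functions $\phi_1,\phi_2$, the map $(a,b)\mapsto P(a\phi_1+b\phi_2)$ is real analytic in the interior of the set where $a\phi_1+b\phi_2$ is summable.
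\end{theorem}

\section{A curve of Gibbs states}\label{s3}

\subsection{Characterization by one parameter}
For an invariant measure $\mu$ and $t\in\mathbb{R}$, let
\[
 \lambda_t(\mu)=t^2\lambda^u(\mu)+(1-t)^2\lambda^s(\mu).
\]
If $\mu$ is ergodic of saddle type, let $t(\mu)=\lambda^s(\mu)/(\lambda^u(\mu)+\lambda^s(\mu))\in(0,1)$. When $h(\mu)>0$, this is the proportion of $\hd\mu$ that comes from the first summand in (\ref{young}).

\begin{proposition}\label{p1}
If $\mu$ is ergodic of saddle type, then
\[
 \hd\mu=\max_{t\in\mathbb{R}}\frac{h(\mu)}{\lambda_t(\mu)}=\frac{h(\mu)}{\lambda_{t(\mu)}(\mu)}.
\]
If moreover $\mu(\Lambda)=1$, then $h(\mu)\le D\lambda_t(\mu)$ for all $t$. When $D>0$, equality holds if and only if $\hd\mu=D$ and $t=t(\mu)$.
\end{proposition}
\begin{proof}
Apply (\ref{young}) and the following identity, valid for $a,b>0$:
\[
 t^2a+(1-t)^2b=\Big(\frac1a+\frac1b\Big)^{-1}+(a+b)\Big(t-\frac b{a+b}\Big)^2.\qedhere
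\]
\end{proof}

\subsection{The induced pressure}
In the rest of this section, $\Lambda$ is locally maximal, $D>0$, and we assume that there is $\chi>0$ with the following property:
\begin{equation}\label{T}\tag{T}
\begin{array}{l}
\text{for each $\kappa>0$ there are $L,\eta>0$ such that $\mu(K(\chi,\kappa,L))>\frac12$}\\
\text{for every ergodic $\mu$ on $\Lambda$ with $\hd\mu>D-\eta$.}
\end{array}
\end{equation}
Take the coding and the number $\kappa$ that Theorem \ref{sarig} gives for this $\chi$. Then take $L,\eta$ from (\ref{T}), and $F$ from Theorem \ref{sarig}(d). We make three reductions.

First, we may assume $\pi(\Sigma)\subset\Lambda$. Indeed, let $N$ be as in the definition of local maximality. Choose $r$ so that the images of all cylinders $[\omega_{-r}\dots\omega_r]$ have diameter less than the distance from $\Lambda$ to $M\setminus N$. Pass to the graph of these blocks, and delete those whose image misses $\Lambda$. A path in the remaining graph codes an orbit that stays in $N$, so the new shift is exactly $\pi^{-1}(\Lambda)$. Since degrees are finite, $F$ is replaced by a finite set.

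Second, by Sinai's lemma (see \cite{Sa2} for countable graphs), we may add bounded H\"older coboundaries to $\phi^u,\phi^s$ so that they depend only on the non-negative coordinates. We identify invariant measures of one-sided shifts with their natural extensions.

Third, an ergodic measure on $\Sigma$ lives on a strongly connected component of the graph. Let $\Sigma_1,\dots,\Sigma_q$ be the shifts of those components which meet $F$ and contain a cycle. By (\ref{T}) and Theorem \ref{sarig}(b),(d), every ergodic $\mu$ on $\Lambda$ with $\hd\mu>D-\eta$ is the image of an ergodic measure on one of them. In the $i$th component, the first-return paths to $F$ are the edges of a strongly connected graph with finitely many vertices. Let $p_i$ be its period and let $F_i$ be one of its cyclic classes. Successive visits to $F$ run cyclically through the classes, so $m[F_i]=m[F]/p_i$ for each invariant $m$ on $\Sigma_i$. Hence there is $\gamma>0$ such that
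\begin{equation}\label{tight}
 m\text{ ergodic on }\Sigma_i,\quad \hd\pi_*m>D-\eta\quad\Longrightarrow\quad m[F_i]>\gamma.
\end{equation}

Let $\overline\Sigma_i$ be the one-sided shift whose symbols are the first-return paths $e$ from $F_i$ to $F_i$, where $e'$ may follow $e$ if it begins where $e$ ends. The graph formed by these paths on the finite set $F_i$ is strongly connected and aperiodic, so $\overline\Sigma_i$ is finitely primitive. Let $\tau$ be the length of the first path. For a function $\phi$ put $\overline\phi=\sum_{j<\tau}\phi\circ\sigma^j$. Summing a geometric series shows that $\overline{\phi^u}$ and $\overline{\phi^s}$ are H\"older on $\overline\Sigma_i$. They are also $O(\tau)$. Define
\[
 \Phi_t=-D\left(t^2\phi^u+(1-t)^2\phi^s\right),\qquad
 Z_n(t)=\sum_{\tau(e)=n}\exp\sup_{[e]}\overline{\Phi_t}.
\]
The last sum is finite because degrees are finite.

\begin{proposition}\label{p2}
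For every $i$ and every $t\in\mathbb{R}$, $\limsup_n\frac1n\log Z_n(t)<0$.
\end{proposition}
\begin{proof}
Suppose not. Then there are $v,w\in F_i$ such that the part $Z'_n$ of the sum coming from paths from $v$ to $w$ satisfies $\log Z'_n\ge-o(n)$ along a sequence $n\to\infty$. Fix a path from $w$ to $v$, of length $\ell$, and append it to each of these paths. Concatenate the resulting loops independently, choosing the one built from $e$ with probability $\exp(\sup_{[e]}\overline{\Phi_t})/Z'_n$. Averaging over $n+\ell$ shifts gives an ergodic measure $m_n$ on $\Sigma_i$ with
\[
 m_n[F_i]\le\frac{\ell+1}{n+\ell},\qquad
 (n+\ell)\Big(h(m_n)+\int\Phi_t\,dm_n\Big)\ge\log Z'_n-O(1).
\]
So $\mu_n=\pi_*m_n$ satisfies $h(\mu_n)\ge D\lambda_t(\mu_n)-o(1)$. By Theorem \ref{sarig}(c), $\lambda_t(\mu_n)\ge\chi/4$, and Proposition \ref{p1} gives $\hd\mu_n\ge D-o(1)$. Since $m_n[F_i]\to0$, this contradicts (\ref{tight}).
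\end{proof}

Let $P_i(t)$ be the pressure of $\overline{\Phi_t}$ on $\overline\Sigma_i$.

\begin{proposition}\label{p3}
The function $P_i$ is real analytic on $\mathbb{R}$. For each $t$ there is an ergodic measure $m_{i,t}$ on $\Sigma_i$, with $m_{i,t}[F_i]>0$, such that every ergodic $m$ on $\Sigma_i$ with $m[F_i]>0$ satisfies
\begin{equation}\label{vp}
 h(\pi_*m)-D\lambda_t(\pi_*m)\le m[F_i]\,P_i(t),
\end{equation}
with equality if and only if $m=m_{i,t}$.
\end{proposition}
\begin{proof}
Since $\overline{\phi^u}$ and $\overline{\phi^s}$ are $O(\tau)$, Proposition \ref{p2} shows that $a\overline{\phi^u}+b\overline{\phi^s}$ is summable for $(a,b)$ near $(-Dt^2,-D(1-t)^2)$. Analyticity then follows from Theorem \ref{mu}.

The Gibbs state of $\overline{\Phi_t}$ gives mass $O(Z_n(t))$ to $\{\tau=n\}$. Hence $\tau$ and $\overline{\Phi_t}$ are integrable, and the Gibbs state is induced by an ergodic measure $m_{i,t}$ on $\Sigma_i$. If $\overline m$ is induced by an ergodic $m$ with $m[F_i]>0$, then $\tau\in L^1(\overline m)$, and the formulas of Abramov and Kac give
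\[
 h(\overline m)+\int\overline{\Phi_t}\,d\overline m=\frac{h(\pi_*m)-D\lambda_t(\pi_*m)}{m[F_i]}.
\]
Since $\overline m$ determines $m$, the rest follows from Theorem \ref{mu}.
\end{proof}

\subsection{Criterion for existence and finiteness}

\begin{theorem}\label{crit}
Let $\Lambda$ be a locally maximal set of a $\mathrm{C}^{1+\alpha}$ surface diffeomorphism. Assume $D>0$ and (\ref{T}). Then the ergodic measures of maximal dimension on $\Lambda$ are the measures $\pi_*m_{i,t}$ with $P_i(t)=0$, and they form a non-empty finite set.
\end{theorem}
\begin{proof}
\emph{Characterization.} Apply (\ref{vp}) to $m_{i,t}$ and use Proposition \ref{p1}. This gives $P_i(t)\le0$. It also shows that, if $P_i(t)=0$, then $\pi_*m_{i,t}$ has dimension $D$ and $t=t(\pi_*m_{i,t})\in(0,1)$.

Conversely, let $\mu$ be ergodic with $\hd\mu=D$. Write $\mu=\pi_*m$ with $m$ ergodic on some $\Sigma_i$, so that $m[F_i]>\gamma$. For $t=t(\mu)$ the left side of (\ref{vp}) is zero. Hence $P_i(t)=0$, equality holds in (\ref{vp}), and $m=m_{i,t}$.

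\emph{Finiteness.} The function $P_i$ is real analytic on $\mathbb{R}$ and all its zeros lie in $(0,1)$. So it is not identically zero, and it has finitely many zeros. There are finitely many indices $i$.

\emph{Existence.} Take ergodic measures $\mu_k$ with $\hd\mu_k\to D$. After passing to a subsequence, they have ergodic lifts $m_k$ on the same $\Sigma_i$, with $m_k[F_i]>\gamma$, and $t_k=t(\mu_k)$ converges to some $t$. By (\ref{vp}) and Proposition \ref{p1},
\[
 P_i(t_k)\ge\gamma^{-1}(\hd\mu_k-D)\,\lambda_{t_k}(\mu_k).
\]
The right side tends to $0$, because Lyapunov exponents are bounded. Therefore $P_i(t)=0$.
\end{proof}

\begin{corollary}\label{cor}
A locally maximal hyperbolic set of a $\mathrm{C}^{1+\alpha}$ surface diffeomorphism, with positive topological entropy, carries only finitely many ergodic measures of maximal dimension.
\end{corollary}
\begin{proof}
Here $D>0$ by (\ref{young}). An ergodic measure of positive dimension gives no mass to sinks or sources. The remaining points of the set lie in one Pesin block, with $\chi$ and $L$ independent of $\kappa$. So (\ref{T}) holds.
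\end{proof}

\begin{rem}
For a mixing basic set no inducing is needed. Ruelle's formula for the second derivative of the pressure gives
\[
 \frac{d^2}{dt^2}P(\Phi_t)=4D^2\sigma_t^2-2D(\lambda^u+\lambda^s).
\]
Here $\sigma_t^2$ is the asymptotic variance of $t\phi^u-(1-t)\phi^s$, and all quantities refer to the Gibbs state of $\Phi_t$. So the measure of maximal dimension is unique if $2D\sigma_t^2<\lambda^u+\lambda^s$ for all $t\in[0,1]$. This is the counterpart of the uniqueness criterion in \cite{L2}. In general, by \cite{Ra}, the pressure has more than one zero on the curve.
\end{rem}

\section{Finitely many ergodic measures of maximal dimension}\label{s4}

In this section $f$ is $\mathrm{C}^\infty$, and $\Lambda$ is a locally maximal set on which $\log|\det Df|\le-c<0$. We first show that, along a maximizing sequence, no part of the Lyapunov exponents is lost in the limit.

\begin{proposition}\label{p4}
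Let $f_k\to f$ in $\mathrm{Diff}^\infty(M)$, and let $\nu_k$ be $f_k$-ergodic measures converging to a measure $\mu$ with $\mu(\Lambda)=1$. Assume that $\inf_kh(\nu_k)>0$ and that $\hd\nu_k\to D'\ge D$. Then $D'=D$, almost every ergodic component of $\mu$ has dimension $D$, and
\[
 \lambda^u(\nu_k)\to\lambda^u(\mu),\qquad\lambda^s(\nu_k)\to\lambda^s(\mu).
\]
\end{proposition}
\begin{proof}
It suffices to treat a subsequence along which the entropies and exponents converge. Their limits are positive by Ruelle's inequality. So $D'>0$, and $t(\nu_k)$ converges to some $t\in(0,1)$. Write $\mu=(1-\beta)\mu_0+\beta\mu_1$ as in Theorem \ref{bcs}. By (\ref{jac}),
\[
 \lim\lambda^s(\nu_k)=\beta\lambda^u(\mu_1)-\int\log|\det Df|\,d\mu\ge\beta\lambda^s(\mu_1)+(1-\beta)c.
\]
Proposition \ref{p1} gives $h(\nu_k)=\hd\nu_k\cdot\lambda_{t(\nu_k)}(\nu_k)$. Letting $k\to\infty$, we obtain
\begin{equation}\label{limit}
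 \beta h(\mu_1)\ge D'\beta\lambda_t(\mu_1)+D'(1-\beta)(1-t)^2c.
\end{equation}

A hyperbolic attracting periodic orbit of $f$ has an open neighbourhood which lies, for all large $k$, in the basin of such an orbit of $f_k$. This neighbourhood has zero $\nu_k$-measure, since $\nu_k$ is ergodic with positive entropy. Hence it has zero $\mu$-measure. There are at most countably many such orbits, so almost every ergodic component $\rho$ of $\mu_1$ has $\lambda^u(\rho)\ge0$, and thus $\lambda^s(\rho)\ge c$. For these components,
\begin{equation}\label{comp}
 \lambda_t(\rho)\ge(1-t)^2c>0\qquad\text{and}\qquad h(\rho)\le D\lambda_t(\rho).
\end{equation}
The second inequality is trivial if $h(\rho)=0$, and otherwise follows from Proposition \ref{p1}.

Integrate (\ref{comp}) and compare with (\ref{limit}). This forces $D'=D$, $\beta=1$, and $h(\rho)=D\lambda_t(\rho)$ for almost every $\rho$. These components have positive entropy, so they have dimension $D$ by Proposition \ref{p1}. Finally, $\beta=1$ gives $\lambda^u(\nu_k)\to\lambda^u(\mu)$, and (\ref{jac}) gives the same for $\lambda^s$.
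\end{proof}

\begin{proposition}\label{p5}
If $D>D_0$, then (\ref{T}) holds.
\end{proposition}
\begin{proof}
Choose $\chi>0$ such that every ergodic measure on $\Lambda$ of dimension greater than $(D+D_0)/2$ has entropy greater than $4\chi$. Such a measure has $\lambda^u,\lambda^s>4\chi$. Suppose that (\ref{T}) fails for some $\kappa$. Then there are ergodic measures $\nu_k$ on $\Lambda$ with
\[
 \hd\nu_k\to D,\qquad\nu_k(K(\chi,\kappa,k))\le\tfrac12.
\]
We may assume that $\nu_k\to\mu$, and that Proposition \ref{p4} applies with $f_k=f$. Put
\[
 R=\max\log\|Df^{\pm1}\|,\qquad\delta=\frac{\min(\kappa,\chi)}{2(3\chi+R)},\qquad\varepsilon=\frac{\delta}{20}.
\]

\emph{Step 1: hyperbolicity at a fixed time.} Let $u_n=\frac1n\log\|Df^n\|$. Almost every component of $\mu$ has dimension $D$, so $u_n$ converges $\mu$-almost everywhere to a limit greater than $4\chi$. Fix $n$ such that
\[
 \int u_n\,d\mu-\lambda^u(\mu)<\varepsilon\chi,\qquad\mu\{u_n>4\chi\}>1-\varepsilon,
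\]
and such that the corresponding inequalities hold for $f^{-1}$. Since $u_n$ is continuous and the exponents converge, all these inequalities hold with $\nu_k$ in place of $\mu$ for large $k$.

Fix such a $k$. Let $E^u,E^s$ be the Oseledets lines of $\nu_k$, and put $\phi^u=\log\|Df|E^u\|$ and $\phi^s=-\log\|Df|E^s\|$. Let
\[
 \psi^u=\frac1n\sum_{j=0}^{n-1}\phi^u\circ f^j,\qquad\psi^s=\frac1n\sum_{j=1}^{n}\phi^s\circ f^{-j}.
\]
The function $u_n-\psi^u$ is non-negative and has integral less than $\varepsilon\chi$. So it exceeds $\chi$ only on a set of measure less than $\varepsilon$. The same argument applies to $f^{-1}$ and $\psi^s$. Hence $\psi^u,\psi^s\ge3\chi$ outside a set $B$ with $\nu_k(B)\le4\varepsilon$.

\emph{Step 2: a Pesin block.} Let $X$ be the set of points $x$ such that, for every $l\ge1$ and both signs,
\[
 \#\{0\le j<l\colon f^{\pm j}x\in B\}\le\delta l.
\]
By the maximal ergodic inequality, $\nu_k(X)\ge1-8\varepsilon/\delta>\frac12$.

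Let $x\in X$, and let $I\subset[i-l,i+l]$ be an interval of $l$ integers. At most $2\delta(|i|+l+1)$ of the points $f^jx$, $j\in I$, belong to $B$. For $*\in\{u,s\}$ we have $|\phi^*|,|\psi^*|\le R$, and the sums of $\phi^*$ and $\psi^*$ along $I$ differ by at most $2nR$. Therefore
\begin{align*}
 \sum_{j\in I}\phi^*(f^jx)&\ge3\chi l-2\delta(3\chi+R)(|i|+l+1)-2nR\\
 &\ge2\chi l-\kappa|i|-(\chi+2nR).
\end{align*}
Take $I=[i,i+l-1]$ for $*=s$, and $I=[i-l,i-1]$ for $*=u$. We get $x\in K(\chi,\kappa,L)$ with $L=e^{\chi+2nR}$. Since $L$ does not depend on $k$, this is a contradiction for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Combine Proposition \ref{p5} with Theorem \ref{crit}. By (\ref{low}), $D>1$ implies $D>D_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $f\in\mathcal{U}$. For $g$ near $f$, the set $\Lambda_g$ lies in a small neighbourhood of $\Lambda_f$. So $\Lambda_g\subset\operatorname{int}N$, and $\log|\det Dg|\le-c/2$ on $\Lambda_g$.

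Let $\mu$ be a measure of maximal dimension for $f$, and let $\varepsilon>0$. We use Katok's approximation theorem in the form \cite[Theorem 3.3]{ACW}. It gives a horseshoe, as close as we like to the support of $\mu$, with topological entropy greater than $h(\mu)-\varepsilon$ and with uniform rates of expansion and contraction within $\varepsilon$ of $\lambda^u(\mu)$ and $\lambda^s(\mu)$. For $g$ near $f$, its continuation lies in $\Lambda_g$, has the same entropy, and has rates within $2\varepsilon$ of these exponents. Applying (\ref{young}) to its measure of maximal entropy shows that $D(\cdot)$ is lower semicontinuous at $f$. This proves (i).

Now let $f_k\to f$ in $\mathcal{U}$, and let $\mu_k$ have maximal dimension for $f_k$. Consider any subsequence along which $\mu_k\to\mu$ and $D(f_k)\to D'$. Then $\mu(\Lambda_f)=1$ and $D'\ge D(f)>1$. By (\ref{low}), the entropies $h(\mu_k)$ are eventually bounded away from zero. Proposition \ref{p4} gives $D'=D(f)$, which proves (ii). It also shows that almost every ergodic component of $\mu$ has maximal dimension, which proves (iii).
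\end{proof}

\begin{rem}\label{henon}
Consider the H\'enon map $(x,y)\mapsto(1-ax^2+y,bx)$, with $a\ne0$ and $0<|b|<1$. Its bounded orbits form a compact set, which carries all invariant measures and is locally maximal in a large disc. The restriction of the map to this disc extends to a diffeomorphism of the sphere, and locally this can be done continuously in $(a,b)$. For the Benedicks--Carleson parameters there is an ergodic SRB measure \cite{BY}. It has $h=\lambda^u>0$, so its dimension is $1+\lambda^u/\lambda^s>1$. Hence Theorems \ref{t1} and \ref{t2} apply on an open set containing all these parameters.
\end{rem}

\section{No ergodic measure of maximal dimension}\label{s5}

We prove Theorem \ref{t3}. In each example $f$ is prescribed on a finite union $N$ of disjoint rectangles, by orientation-preserving smooth embeddings with disjoint images. By the disc theorem it extends to a $\mathrm{C}^\infty$ diffeomorphism of the sphere. We take $\Lambda=\bigcap_nf^n(N)$ and write $I=[-1,1]$.

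\subsection{Exponents bounded away from zero}
We join an area-contracting horseshoe to an area-expanding one by a flat tangency. Horseshoes with internal tangencies whose exponents stay away from zero were studied in \cite{CLR}. Here we need a whole Cantor set of tangencies, which lets an orbit take its expansion from the first horseshoe and its contraction from the second.

\emph{The map.} Let $0<\rho\le1/27$, to be fixed later, and put
\[
 a_\pm(x)=\frac x3\pm\frac35,\qquad b_\pm(x)=\frac x{27}\pm\frac25,\qquad
 b_{\rm in}(x)=\rho x-\frac15,\qquad b_{\rm out}(x)=\rho x+\frac15.
\]
Let $J=[-\frac15,\frac15]$. The intervals $a_-(I),J,a_+(I)$ are disjoint and lie in the interior of $I$. The four intervals $b_*(I)$ lie in $[-0.45,0.45]$, at mutual distances greater than $\frac1{10}$. Let $\psi\colon J\to I$ be the odd $\mathrm{C}^\infty$ homeomorphism given by $\psi(x)=\exp(1-\frac1{5x})$ for $x>0$. For $x\ne0$,
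\begin{equation}\label{psi}
 \psi'=5|\psi|\log^2(e/|\psi|).
\end{equation}
Take two disjoint translates $A,B$ of $[-2,2]^2$, each with its own coordinates, and define $f$ on six rectangles by
\[
\begin{array}{lll}
 A\to A\colon&(a_\pm(x),y)\mapsto(x,b_\pm(y)),&(x,y)\in I^2,\\
 A\to B\colon&(x,y)\mapsto(y+\psi(x),-x),&(x,y)\in J\times I,\\
 B\to B\colon&(b_\pm(x),y)\mapsto(x,a_\pm(y)),&(x,y)\in I^2,\\
 B\to A\colon&(b_{\rm out}(x),y)\mapsto(x,b_{\rm in}(y)),&(x,y)\in I^2.
\end{array}
\]
Both coordinates of a point of $\Lambda$ are interior to $I$, and at a passage from $A$ to $B$ we have $|\psi(x)|\le0.9$. So $\Lambda\subset\operatorname{int}N$.

Put $\Delta=\log4/\log3$. An ergodic measure which stays in $A$, or stays in $B$, has entropy at most $\log2$, and $\{\lambda^u,\lambda^s\}=\{\log3,\log27\}$. Its dimension is at most $\frac23\Delta$. Every other ergodic measure can be induced on the set of points which have just passed from $B$ to $A$.

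\emph{The return map.} A return consists of $n\ge0$ steps in $A$ with signs $i_1,\dots,i_n$, a passage to $B$, then $m\ge0$ steps in $B$ with signs $k_1,\dots,k_m$, and a passage to $A$. Let $w$ be this pair of words. The return time is $\tau=n+m+2$. Suppose that the return takes $(x_0,b_{\rm in}(z_0))$ to $(x_1,b_{\rm in}(z_1))$, and let $x\in J$ be the first coordinate just before the passage to $B$. Then
\begin{gather}
 \psi(x)=b_{k_1}\cdots b_{k_m}b_{\rm out}(x_1)-b_{i_n}\cdots b_{i_1}b_{\rm in}(z_0),\label{cross}\\
 x_0=a_{i_1}\cdots a_{i_n}(x),\qquad z_1=a_{k_m}\cdots a_{k_1}(-x).\notag
\end{gather}
Let $j$ be the length of the longest common prefix of $i_n\dots i_1$ and $k_1\dots k_m$, and write $n=j+n'$, $m=j+m'$. For all $x_1,z_0\in I$, the right side of (\ref{cross}) has modulus between $27^{-j}/10$ and $27^{-j}$. By (\ref{psi}), the number $\theta=\psi'(x)$ satisfies
\begin{equation}\label{theta}
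 \tfrac12(j+1)^2\,27^{-j}\le\theta\le60\,(j+1)^2\,27^{-j}.
\end{equation}
So the equations above define a map $(x_1,z_0)\mapsto(x_0,z_1)$ of $I^2$ into itself which is $4\rho$-Lipschitz in the maximum norm. By the contraction principle, every bi-infinite sequence of pairs $w$ is realized by exactly one orbit. Thus the return map, on the points that return infinitely often in both directions, is isomorphic to the full shift on these pairs.

\emph{The exponents.} The derivative of a return is
\[
 \begin{pmatrix}\rho^{-1}27^m&0\\0&\rho\,3^{-m}\end{pmatrix}
 \begin{pmatrix}\theta&1\\-1&0\end{pmatrix}
 \begin{pmatrix}3^n&0\\0&27^{-n}\end{pmatrix}
 =U\begin{pmatrix}1&81^{-n}\theta^{-1}\\-\rho^2\,81^{-m}\theta^{-1}&0\end{pmatrix},
\]
where $U=\rho^{-1}\theta\,3^n27^m$. Its determinant is $9^{m-n}$. By (\ref{theta}), $81^{-n}\theta^{-1}$ and $81^{-m}\theta^{-1}$ are at most $2$. So the cone $\{(\xi,\zeta)\colon|\zeta|\le|\xi|/4\}$ is invariant, and in it $|\xi|$ is multiplied by a factor between $U/2$ and $2U$. Define
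\begin{align*}
 u(w)&=\log\tfrac1{4\rho}+2\log(j+1)+(j+n'+3m')\log3,\\
 s(w)&=\log\tfrac1{4\rho}+2\log(j+1)+(j+3n'+m')\log3.
\end{align*}
Let $\mu$ be ergodic with induced measure $\overline\mu$. Let $\overline h,\overline\lambda{}^u,\overline\lambda{}^s$ denote $h(\mu),\lambda^u(\mu),\lambda^s(\mu)$ multiplied by $\int\tau\,d\overline\mu$. The cone estimate, (\ref{theta}) and (\ref{jac}) give
\begin{equation}\label{exps}
 0\le\overline\lambda{}^u-\int u\,d\overline\mu=\overline\lambda{}^s-\int s\,d\overline\mu\le7.
\end{equation}
Since $u,s\ge\frac12\tau\log3$, we get $\lambda^u(\mu),\lambda^s(\mu)\ge\frac12\log3$.

\emph{Every measure has dimension less than $\Delta$.} Let $t=t(\mu)$ and $g=t^2u+(1-t)^2s$. We have $t^2+(1-t)^2\ge\frac12$, while $t^2+3(1-t)^2$ and $3t^2+(1-t)^2$ are at least $\frac34$. Hence
\[
 e^{-\Delta g(w)}\le(4\rho)^{\Delta/2}(j+1)^{-\Delta}\,2^{-j}\,2^{-3(n'+m')/2}.
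\]
There are at most $2^{j+n'+m'}$ pairs $w$ with given $j,n',m'$. Therefore
\[
 \sum_we^{-\Delta g(w)}\le(4\rho)^{\Delta/2}\,(1-2^{-1/2})^{-2}\sum_{j\ge0}(j+1)^{-\Delta}.
\]
As $\Delta>1$, we can fix $\rho$, independently of $\mu$, so that the right side is less than $1$. By Abramov's formula, Jensen's inequality and (\ref{exps}),
\[
 \overline h\le-\sum_w\overline\mu[w]\log\overline\mu[w]
 \le\Delta\int g\,d\overline\mu+\log\sum_we^{-\Delta g(w)}
 <\Delta\left(t^2\overline\lambda{}^u+(1-t)^2\overline\lambda{}^s\right).
\]
Proposition \ref{p1} now gives $\hd\mu<\Delta$.

\emph{The supremum is $\Delta$.} Let $\overline\mu$ be the uniform Bernoulli measure on the $2^j$ pairs with a given $j$ and $n'=m'=0$. Then $\overline h=j\log2$. By (\ref{exps}), both $\overline\lambda{}^u$ and $\overline\lambda{}^s$ equal $j\log3+O(\log j)$. So $\hd\mu\to\Delta$ as $j\to\infty$, while $h(\mu)\to\frac12\log2$. This proves Theorem \ref{t3}(i).

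\subsection{An area-contracting example}
Let $b_0(x)=x(1+2x^2)^{-1/2}$ and $b_1(x)=x/10+4/5$. For $c\ge3$ define
\[
 f(b_i(x),y)=\big(x,\ e^{-c}y+(-1)^i/2\big),\qquad(x,y)\in I^2,\ i=0,1.
\]
Then $\Lambda\subset\operatorname{int}N$ and $|\det Df|\le10e^{-c}<1$ on $N$. Apart from the Dirac mass at the fixed point with $x=0$, every ergodic measure can be induced on the symbol $1$.

In the first coordinate, the inverse branch with return time $\tau=n$ is $b_1b_0^{n-1}$, acting on $b_1(I)$. Its derivative is $\frac1{10}(1+2(n-1)x^2)^{-3/2}\asymp n^{-3/2}$. So minus the logarithm of this derivative defines a positive H\"older function $\phi$ on the full shift over $n\ge1$. The pressure $P(-d\phi)$ tends to $+\infty$ as $d\downarrow\frac23$. It is negative at $d=1$, because the images of the branches leave a gap. Let $d\in(\frac23,1)$ be its zero. Approximating by finite subalphabets gives measures with $h/\lambda^u\to d$, so $D\ge d$.

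By \cite{MU}, adding a bounded coboundary to $-d\phi$ gives a function $n\omega\mapsto\log p_n(\omega)$ with $\sum_np_n(\omega)=1$. We have $p_n\asymp n^{-1-\gamma}$, where $\gamma=\frac32d-1\in(0,\frac12)$. Choose $C$ with $2d\phi\le C\log(\tau+1)$. None of these objects depends on $c$.

Let $\mu$ be ergodic with induced measure $\overline\mu$, and write $t=t(\mu)=1-\varepsilon$. With the notation of the previous example, $\overline\lambda{}^u=\int\phi\,d\overline\mu$ and $\overline\lambda{}^s=c\int\tau\,d\overline\mu$. Since $1-t^2\le2\varepsilon$, Jensen's inequality gives
\[
 \overline h-d\left(t^2\overline\lambda{}^u+\varepsilon^2\overline\lambda{}^s\right)\le\log\sup_\omega\sum_np_n(\omega)\,(n+1)^{C\varepsilon}e^{-dc\varepsilon^2n}.
\]
As $dc\ge1$, the last sum is at most
\[
 1+\sum_np_n\big((n+1)^{C\varepsilon}-1\big)-\sum_np_n\big(1-e^{-\varepsilon^2n}\big)\le1+C_1\varepsilon-C_2\varepsilon^{2\gamma}
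\]
for small $\varepsilon$, where $C_1,C_2>0$ do not depend on $c$ or $\omega$. Because $2\gamma<1$, this is less than $1$ for all $\varepsilon$ below some $\varepsilon_0$ independent of $c$. For $\varepsilon\ge\varepsilon_0$, the sum is at most $\sum_np_ne^{\varepsilon n(C-dc\varepsilon_0)}$, which is uniformly less than $1$ once we fix $c>C/(d\varepsilon_0)$. In both cases Proposition \ref{p1} gives $\hd\mu<d$. Hence $D=d$ is not attained, and Theorem \ref{t3}(ii) is proved.

\begin{thebibliography}{99}

\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021), 107496; arXiv:1709.04983.

\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BW} L. Barreira and C. Wolf, \emph{Measures of maximal dimension for hyperbolic diffeomorphisms}, Comm. Math. Phys. 239 (2003), 93--113.

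\bibitem{BY} M. Benedicks and L.-S. Young, \emph{Sinai--Bowen--Ruelle measures for certain H\'enon maps}, Invent. Math. 112 (1993), 541--576.

\bibitem{Bu} J. Buzzi, \emph{Discontinuity of Lyapunov exponents vs entropy for smooth surface diffeomorphisms}, arXiv:2606.30956.

\bibitem{BCS1} J. Buzzi, S. Crovisier and O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022), 421--508.

\bibitem{BCS2} J. Buzzi, S. Crovisier and O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. 230 (2022), 767--849.

\bibitem{BCS3} J. Buzzi, S. Crovisier and O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.

\bibitem{CLR} Y. Cao, S. Luzzatto and I. Rios, \emph{Some non-hyperbolic systems with strictly non-zero Lyapunov exponents for all invariant measures: horseshoes with internal tangencies}, Discrete Contin. Dyn. Syst. 15 (2006), 61--71.

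\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms II}, Ann. of Math. 122 (1985), 540--574.

\bibitem{L1} N. Luzia, \emph{Measure of full dimension for some nonconformal repellers}, Discrete Contin. Dyn. Syst. 26 (2010), 291--302.

\bibitem{L2} N. Luzia, \emph{On the uniqueness of an ergodic measure of full dimension for non-conformal repellers}, arXiv:1606.06783.

\bibitem{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph Directed Markov Systems}, Cambridge University Press, 2003.

\bibitem{N} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989), 215--235.

\bibitem{Ra} M. Rams, \emph{Measures of maximal dimension for linear horseshoes}, Real Anal. Exchange 31 (2005/06), 55--62.

\bibitem{Sa1} O. Sarig, \emph{Symbolic dynamics for surface diffeomorphisms with positive entropy}, J. Amer. Math. Soc. 26 (2013), 341--426.

\bibitem{Sa2} O. Sarig, \emph{Bernoulli equilibrium states for surface diffeomorphisms}, J. Mod. Dyn. 5 (2011), 593--608.

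\bibitem{UW} M. Urba\'nski and C. Wolf, \emph{Ergodic theory of parabolic horseshoes}, Comm. Math. Phys. 281 (2008), 711--751.

\bibitem{W} C. Wolf, \emph{On measures of maximal and full dimension for polynomial automorphisms of $\mathbb{C}^2$}, Trans. Amer. Math. Soc. 355 (2003), 3227--3239.

\bibitem{Y} L.-S. Young, \emph{Dimension, entropy and Lyapunov exponents}, Ergodic Theory Dynam. Systems 2 (1982), 109--124.

\end{thebibliography}
\end{document}
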